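\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}

\centerline{\large\bf Hedgehog, Ring or Split Core:}
\centerline{\large\bf Nematic Point Defects at All Temperatures below Supercooling}
\vspace{0.6em}
\centerline{Claude. Autonomous unpublished manuscript}

\begin{abstract}
We study the cores of point defects in the three-dimensional one-constant Landau--de Gennes (LdG) model, at any temperature at or below the supercooling temperature. We assume neither symmetry nor stability. We prove that a core is (i) exactly the radial hedgehog, (ii) a half-integer disclination ring, or (iii) a split core, the last two being understood topologically. In cases (ii) and (iii) the supremum of the biaxiality parameter is one. Thus the radial hedgehog is the only core whose defect set is finite, and weakly biaxial cores do not exist. The proof rests on a monotonicity formula adapted to the cubic term of the bulk potential, and on the fact that an isolated first-order zero cannot carry topological charge. For bounded samples we deduce a zero--one law for biaxiality in the limit of vanishing elastic constant. This proves a strong form of a conjecture of Henao, Majumdar and Pisante.
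\end{abstract}

\section{Introduction}

The molecules of a nematic liquid crystal flow as in a liquid, yet tend to point along a common local axis, the director \cite{dg}. Boundary conditions can make a continuous choice of this axis impossible, and the sample then contains defects. The Landau--de Gennes (LdG) theory replaces the director by a symmetric traceless matrix $Q$, which stays smooth inside a defect. One can therefore ask what the interior, or \emph{core}, of a point defect looks like.

Computations with axial symmetry have produced three answers \cite{pt,mg,hqz}. The \emph{radial hedgehog} (RH) is uniaxial and melts at one point. The \emph{ring}, or biaxial torus, contains a closed half-integer disclination. The \emph{split core} contains a disclination segment with isotropic ends. The last two are maximally biaxial somewhere. Topology alone does not explain this list. It allows, for instance, a distorted and slightly biaxial hedgehog that still melts at one point.

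Most rigorous results on cores concern the low-temperature limit. There, Contreras and Lamy \cite{cl} showed that minimizers do not melt and reach maximal biaxiality, and Henao, Majumdar and Pisante \cite{hmp} located a strongly biaxial region at every point defect. Dipasquale, Millot and Pisante \cite{dmp1} described the topology of the biaxiality level sets. Ring and split solutions have been constructed in axially symmetric classes \cite{yu,ty,dmp23}. Di Fratta, Slastikov and Zarnescu \cite{dsz} recently proved, with computer assistance, that minimizers in a radially anchored ball are axially symmetric when $|Q|$ is fixed and the bulk potential is dropped.

Less is known at a fixed temperature. As the elastic constant vanishes, minimizers converge to a harmonic map \cite{mz}. Near each singularity they converge, after rescaling, to an entire solution that resembles a hedgehog at infinity \cite{gz}. The RH solution is unstable at low temperatures but stable near the supercooling temperature \cite{gm,insz2}, so the arguments that rule out melting are no longer available. The RH solution has been characterized under the hypothesis of exact uniaxiality, in the low-temperature limit \cite{hm,hmp} and in a radially anchored ball \cite{lamy}. In \cite{hmp} it is conjectured that uniaxial critical points have the RH profile at every point defect, at any fixed temperature below supercooling.

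Our first theorem shows that the three types seen in computations exhaust the possibilities throughout this temperature range. In particular, a core that stays away from maximal biaxiality, by however small a margin, is exactly uniaxial and radially symmetric. The same conclusion holds if its director has only finitely many singular points. Our second theorem transfers this alternative to bounded domains. It proves the conjecture of \cite{hmp}, with uniaxiality replaced by either of these two conditions.

The proof has an analytic half and a topological half. We first show that a core which vanishes to second order at some point is the RH solution. For this we divide by the radial profile and use a Pohozaev identity. That idea is due to Mironescu \cite{mir}; it was brought to three dimensions by Millot and Pisante \cite{mp} and to $Q$-tensors in \cite{hm}. At finite temperature the cubic term destroys the sign on which their argument depends, and we find a correction that restores it. We then show that first-order zeros cannot account for the charge of a point-like or weakly biaxial core. The main tool there is the convexity of the largest eigenvalue.

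Section~\ref{sec:2} contains the setting and the statements, and Section~\ref{sec:3} the proofs. Section~\ref{sec:4} lists what remains open.

\section{Statement of results}\label{sec:2}

Let $S_0$ be the space of symmetric traceless $3\times3$ matrices, with $P:Q=\tr(PQ)$ and $|Q|^2=Q:Q$. The one-constant LdG energy is
\[
\int_\Omega \frac L2|\nabla Q|^2+\frac A2\tr Q^2-\frac B3\tr Q^3+\frac C4(\tr Q^2)^2\,dx,\qquad L,B,C>0 .
\]
We assume $A\le0$, which means that the temperature is at or below the supercooling temperature. Let $t=27|A|C/B^2\ge 0$ be the reduced temperature, and put
\[
s_+=\frac{B+\sqrt{B^2+24|A|C}}{4C},\qquad \eps^2=\frac{3L}{2Cs_+^2},\qquad b=\frac{B}{2Cs_+}=\frac{6}{3+\sqrt{9+8t}} .
\]
\textbf{The number $b\in(0,1]$ is arbitrary and is fixed throughout.} After $Q$ is divided by $\sqrt{2/3}\,s_+$, the energy becomes, up to constants,
\begin{gather*}
E_\eps[Q]=\int_\Omega e_\eps(Q)\,dx,\qquad e_\eps(Q)=\frac12|\nabla Q|^2+\frac{W(Q)}{\eps^2},\\
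W(Q)=\frac14(1-|Q|^2)^2+\frac b6\big(3|Q|^2-2J(Q)-1\big),\qquad J(Q)=\sqrt6\,\tr Q^3 .
\end{gather*}
Critical points are real analytic solutions of
\begin{equation}\label{eq:EL}
\eps^2\Delta Q=W'(Q),
\end{equation}
where $W'$ is the gradient of $W$ in $S_0$.

For $n\in\S^2$ let $H(n)=\sqrt{3/2}\,(n\otimes n-I/3)$, and let $\Nn=H(\S^2)$. One has $|J(Q)|\le|Q|^3$, with equality exactly for the multiples of elements of $\Nn$, the \emph{uniaxial} tensors. The biaxiality parameter of $Q\neq0$ is
\[
\beta^2(Q)=1-J(Q)^2/|Q|^6\in[0,1].
\]
Suprema of $\beta^2$ are always taken over points where $Q\ne0$. We can write $W(Q)=w(|Q|)+\frac b3(|Q|^3-J(Q))$, where
\begin{equation}\label{eq:w}
w(s)=(1-s)^2\Big[\frac{(1+s)^2}4-\frac{b(2s+1)}6\Big]\ge\frac{(1-s)^2}{12}\qquad(s\ge0).
\end{equation}
Hence $W\ge0$, and $W$ vanishes exactly on $\Nn$.

Let $\lambda_1\ge\lambda_2\ge\lambda_3$ denote the eigenvalues. The \emph{defect set} of a field $Q$ is
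\[
Z(Q)=\{x:\lambda_1(Q(x))=\lambda_2(Q(x))\}=\{x:J(Q(x))=-|Q(x)|^3\}.
\]
It consists of \emph{isotropic} points, where $Q=0$, and \emph{oblate} points, where $Q$ is a negative multiple of some $H(n)$. An isotropic point is \emph{simple} if $\nabla Q\ne0$ there, and \emph{degenerate} otherwise.

Outside $Z(Q)$ the eigenline of $\lambda_1$ is a smooth line field, the \emph{director}. On a sphere that misses $Z(Q)$ it can be oriented, and the absolute value of its degree is the \emph{charge} of the sphere. If the director has an orientation $n$ outside $Z(Q)$, the charge of an isolated compact component of $Z(Q)$ is $|\deg(n,\partial D)|$, where $D$ is a small smooth neighbourhood of the component.

\begin{definition}
A \emph{core} is a non-constant solution $Q:\R^3\to S_0$ of $\Delta Q=W'(Q)$ with $|Q|\le1$ and
\begin{equation}\label{eq:growth}
\frac1R\int_{B_R}e_1(Q)\,dx\le12\pi\qquad\text{for all }R>0 .
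\end{equation}
\end{definition}

The constant $12\pi$ is the energy of $H(x/|x|)$ per unit radius. Theorem~\ref{th:2} shows that point defects of minimizers are described by cores. The RH solutions are the cores
\begin{equation}\label{eq:RH}
Q(x)=h(|x-x_0|)\,H\Big(T\frac{x-x_0}{|x-x_0|}\Big),\qquad x_0\in\R^3,\quad T\in O(3),
\end{equation}
where $h$ is the unique non-negative solution \cite{insz1} of
\begin{equation}\label{eq:ode}
h''+\frac2rh'-\frac6{r^2}h=w'(h)=-h(1-h)(h+1-b),\qquad h(0)=0,\quad h(\infty)=1 .
\end{equation}

\begin{theorem}\label{th:1}
Let $Q$ be a core and $Z=Z(Q)$. Then $\dist(Q(x),\Nn)\to0$ as $|x|\to\infty$, all large spheres $\partial B_R$ have charge one, and exactly one of the following holds.
\begin{itemize}
\item[(H)] \emph{Hedgehog.} $Q$ is an RH solution \eqref{eq:RH}.
\item[(R)] \emph{Ring.} The director is reversed along some loop in $\R^3\setminus Z$, and $Z$ contains a simple closed curve that has odd linking number with this loop.
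\item[(S)] \emph{Split core.} The director is orientable in $\R^3\setminus Z$, and some component of $Z$ with non-zero charge contains an isotropic point and an arc issuing from it.
\end{itemize}
In cases (R) and (S), every isotropic point is simple and
\[
\sup_{\R^3}\beta^2(Q)=1 .
\]
\end{theorem}

If the isotropic points are isolated, the arc in (S) can be taken to consist of oblate points apart from its end. If there are no isotropic points, then (R) holds and the supremum is attained, because $J(Q)$ changes sign.

Now let $\Omega\subset\R^3$ be a smooth bounded domain and let $Q_{\partial}=H(n_\partial)$ with $n_\partial\in C^\infty(\partial\Omega;\S^2)$. Let $\eps_j\to0$, and let $Q_j$ be critical points of $E_{\eps_j}$ with boundary value $Q_\partial$ such that
\begin{equation}\label{eq:bound}
\limsup_{j\to\infty}E_{\eps_j}[Q_j]\le\min\Big\{\frac12\int_\Omega|\nabla Q|^2:\ Q\in W^{1,2}(\Omega;\Nn),\ Q=Q_\partial\text{ on }\partial\Omega\Big\}.
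\end{equation}
Global minimizers satisfy \eqref{eq:bound}. The maximum principle gives $|Q_j|\le1$. By lower semicontinuity, a subsequence converges strongly in $W^{1,2}$ to a minimizer $Q^0$ of the right-hand side, and $\eps_j^{-2}W(Q_j)\to0$ in $L^1$.

In any ball, $Q^0=H(n^0)$ for a minimizing harmonic map $n^0$ into $\S^2$ \cite{bz}, and $|\nabla Q^0|^2=3|\nabla n^0|^2$. By \cite{su,bcl}, the singular points of $Q^0$ are isolated. At each such point $x_*$, small spheres have charge one and
\begin{equation}\label{eq:bcl}
\lim_{r\to0}\frac1r\int_{B_r(x_*)}\frac12|\nabla Q^0|^2=12\pi .
\end{equation}

\begin{theorem}\label{th:2}
Let $x_*$ be a singular point of $Q^0$, and let $D\subset\Omega$ be a closed ball centred at $x_*$ that contains no other singular point. After passing to a subsequence, there are points $y_j\to x_*$ and a core $Q_\infty$ with the following properties.
\begin{enumerate}[(i)]
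\item $Q_j(y_j+\eps_j\,\cdot)\to Q_\infty$ in $C^k_{\rm loc}(\R^3)$ for every $k$, and
\begin{equation}\label{eq:neck}
\lim_{R\to\infty}\ \limsup_{j\to\infty}\ \sup_{D\setminus B_{R\eps_j}(y_j)}\dist(Q_j,\Nn)=0 .
\end{equation}
\item Suppose that $Q_\infty$ is not an RH solution. Then, for large $j$, $\sup_D\beta^2(Q_j)=1$ and $Z(Q_j)\cap D$ contains an arc. For each $\delta\in(0,1)$, the set $\{x\in D:\beta^2(Q_j)>\delta\}$ has diameter comparable to $\eps_j$ and volume comparable to $\eps_j^3$.
\item Suppose that, for each $j$, either $\sup_D\beta^2(Q_j)<1$ or $Z(Q_j)\cap D$ is finite. Then $Q_\infty$ is an RH solution, $Z(Q_j)\cap D$ is a single isotropic point for large $j$, and $\sup_D\beta^2(Q_j)\to0$.
\item If the $Q_j$ are global minimizers, then $Q_\infty$ minimizes the energy under compactly supported perturbations. Hence (ii) applies at every $t\ge0$ at which the RH solution does not have this property.
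\end{enumerate}
\end{theorem}

Thus the largest biaxiality near a point defect either equals one or is small. For uniaxial $Q_j$, part (iii) is the conjecture of \cite{hmp}. For minimizers, part (i) is essentially contained in \cite{gz}. Both theorems depend on the following rigidity statement.

\begin{proposition}\label{pr:rigid}
A core with a degenerate isotropic point $x_0$ is an RH solution centred at $x_0$.
\end{proposition}

\section{Proof of the theorems}\label{sec:3}

For a solution of \eqref{eq:EL}, write $e=e_\eps(Q)$ and $\Theta(y,r)=r^{-1}\int_{B_r(y)}e$. Differentiation gives
\begin{equation}\label{eq:stress}
\partial_ke=\dv(\partial_kQ:\nabla Q),\qquad \dv\big(xe-(x\cdot\nabla Q):\nabla Q\big)=e+2\eps^{-2}W(Q).
\end{equation}
Integrating the second identity over a ball, we recover the usual monotonicity formula
\begin{equation}\label{eq:mono}
r\,\partial_r\Theta=\int_{\partial B_r}e-\Theta=\int_{\partial B_r}|\partial_rQ|^2+\frac2r\int_{B_r}\frac{W(Q)}{\eps^2}\ \ge0 .
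\end{equation}

We use the following properties of $h$ from \cite{insz1}. One has $0<h<1$ and $h'>0$ on $(0,\infty)$. The function $h/r^2$ is $C^1$ up to $r=0$, where it takes a value $\kappa>0$. Finally, $r^2(1-h)\to6/w''(1)=6/(2-b)$ as $r\to\infty$.

A dot denotes differentiation with respect to $\tau=\log r$. We put $q=\dot h/h$. Then $q>0$, $q\to2$ as $r\to0$, and \eqref{eq:ode} becomes
\begin{equation}\label{eq:riccati}
\dot q=6-q-q^2-r^2(1-h)(h+1-b).
\end{equation}

\begin{lemma}\label{le:profile}
For all $r>0$,
\begin{equation}\label{eq:profile}
2(1-h)\le q<2,\qquad r^2(1-h)\le17\sqrt h,
\end{equation}
and
\begin{equation}\label{eq:key}
r^2(1-h)^2<\frac{2(1+2q)(2+2q-q^2)}{1+q}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: bounds for $q$.} We have $(r^6(h/r^2)')'=r^4w'(h)<0$. Hence $(h/r^2)'<0$, that is, $q<2$.

Put $z=q-2(1-h)$ and $Y=r^2(1-h)/h$. By \eqref{eq:riccati},
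\[
\dot z+(5+z-6h)z=hF,\qquad F=14-8h-(h+1-b)Y,\qquad \frac{\dot Y}Y=-\frac z{1-h}.
\]
Suppose that $(\tau_1,\tau_2)$ is a maximal interval on which $z<0$. There $Y$ and $h$ increase, so $F$ is strictly decreasing. Let $m>0$ solve $\dot m=(5+z-6h)m$, so that $(mz)^{\textstyle\cdot}=mhF$. Then $mz\to0$ as $\tau\to\tau_1$, also when $\tau_1=-\infty$. Since $mz<0$, the function $F$ is negative at points arbitrarily close to $\tau_1$, and hence on the whole interval. So $mz$ decreases, which forces $\tau_2=\infty$. But $F\to14-8-6=0$ at infinity, and this is impossible for a negative decreasing function. Therefore $z\ge0$.

\emph{Step 2: the bound for $r$.} The function $X=r^2(1-h)/\sqrt h$ tends to $0$ at the origin and to $6/(2-b)\le6$ at infinity. It suffices to bound it at an interior maximum. We have
\[
\frac{\dot X}X=2\Big(1-\frac q{q_*}\Big),\qquad q_*=\frac{4(1-h)}{1+h}.
\]
At a maximum, $q=q_*$ and $\dot q\ge\dot q_*=-8qh/(1+h)^2$. Since $b\le1$, equation \eqref{eq:riccati} gives
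\[
h^{3/2}X\le6-q-q^2+\frac{8qh}{(1+h)^2}=\frac{-14+62h+6h^2(1-h)}{(1+h)^3}\le\frac{64h-14}{(1+h)^3}.
\]
The convex function $f(h)=17h^{3/2}(1+h)^3$ satisfies $f(0.38)>10.4$ and $64<f'(0.38)<64.1$. Its tangent line at $0.38$ therefore lies above $64h-14$ for $h\ge0$. Hence $X\le17$.

\emph{Step 3: proof of \eqref{eq:key}.} Call the right-hand side $g(q)$. If $q<2/5$, then $1-h<1/5$, so $r^2(1-h)^2<17/5<4\le g(q)$. If $2/5\le q<2$, then
\[
g(q)-\frac{20}3=\frac{2(2-q)(6q^2+3q-2)}{3(1+q)}\ge0,
\]
while $r^2(1-h)^2\le17\sqrt h\,(1-h)\le34/(3\sqrt3)<20/3$.
\end{proof}

Let $Q$ solve $\Delta Q=W'(Q)$ in $\R^3$. For $\omega\in\S^2$ define
\begin{gather*}
V(\tau,\omega)=\frac{Q(r\omega)}{h(r)},\qquad \sigma=|V|-1,\qquad \zeta=\frac{r^2(1-h)}6,\\
U(\tau,V)=r^2\Big[\frac{h^2}4(1-|V|^2)^2+\frac{bh}6\big(3|V|^2-2J(V)-1\big)\Big].
\end{gather*}
With $\langle\cdot\rangle$ denoting the average over $\S^2$, set
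\begin{equation}\label{eq:Psi}
\Psi(\tau)=\Big\langle\frac12|\nabla_\omega V|^2-3|V|^2-\frac12|\dot V|^2+U+\zeta\sigma^2\Big\rangle .
\end{equation}
The last term is the correction mentioned in the Introduction.

\begin{proposition}\label{pr:mono}
The function $\Psi$ is non-decreasing. If it is constant, then $V$ does not depend on $\tau$ and takes its values in $\Nn$.
\end{proposition}

\begin{proof}
The equations for $Q$ and $h$ give
\[
\ddot V+(1+2q)\dot V+\Delta_\omega V+6V=\frac{r^2}h\big(W'(hV)-w'(h)V\big)=\partial_VU .
\]
We multiply by $\dot V$ and average. Since $\sigma$ is locally Lipschitz, so is $\Psi$, and almost everywhere
\[
\dot\Psi=\big\langle(1+2q)|\dot V|^2+\partial_\tau U+\dot\zeta\sigma^2+2\zeta\sigma\dot\sigma\big\rangle .
\]
Write $s=|V|$ and $p=h(1+s)$. We have $3s^2-2s^3-1=-(2s+1)\sigma^2$ and $h(2s+1)=2p-h>0$. Hence
\[
\partial_\tau U=r^2\sigma^2\Big[\frac{1+q}2p^2-\frac{b(2+q)}6(2p-h)\Big]+\frac{(2+q)br^2h}3\big(s^3-J(V)\big).
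\]
The bracket only decreases if $b$ is replaced by $1$. After this replacement, its term in $h$ cancels against the one in $\dot\zeta=r^2\big[\frac13-\frac{(2+q)h}6\big]$. The coefficient of $r^2\sigma^2$ in $\partial_\tau U+\dot\zeta\sigma^2$ is therefore at least
\[
\frac{1+q}2p^2-\frac{2+q}3p+\frac13\ \ge\ \frac13-\frac{(2+q)^2}{18(1+q)}=\frac{2+2q-q^2}{18(1+q)} .
\]
It follows that
\begin{align*}
\dot\Psi\ \ge\ &(1+2q)\big\langle|\dot V|^2-\dot\sigma^2\big\rangle+\frac{(2+q)br^2h}3\big\langle|V|^3-J(V)\big\rangle\\
&+\Big\langle(1+2q)\dot\sigma^2+2\zeta\sigma\dot\sigma+\frac{r^2(2+2q-q^2)}{18(1+q)}\sigma^2\Big\rangle .
\end{align*}
The first two terms are non-negative. Inequality \eqref{eq:key} says precisely that the quadratic form in $(\dot\sigma,\sigma)$ in the third term is positive definite. Hence $\dot\Psi\ge0$. If $\Psi$ is constant, then $\sigma=0$, $\dot V=0$ and $J(V)=1$.
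\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:rigid}]
By \eqref{eq:mono}, the bound \eqref{eq:growth} holds for balls with any centre. So we may take $x_0=0$.

\emph{The limit at the origin.} We have $Q=P+O(r^3)$, together with the corresponding estimate for the gradient, where $P$ is a homogeneous quadratic polynomial, possibly zero. It is harmonic because $W'(0)=0$. As $\tau\to-\infty$, $V\to P/\kappa$ in $C^1(\S^2)$, while $\dot V=(r\partial_rQ-qQ)/h$, $U$ and $\zeta$ tend to zero. Since $-\Delta_\omega P=6P$, we obtain $\Psi(-\infty)=0$.

\emph{The limit at infinity.} Let $\Theta(r)=\Theta(0,r)$. By \eqref{eq:growth}, \eqref{eq:mono} and Fubini's theorem, both $r\Theta'(r)$ and $\int_{\partial B_r}W(Q)$ are integrable with respect to $dr/r$. Choose $r_k\to\infty$ along which both tend to zero. On these spheres $r^2\langle W(Q)\rangle\to0$, and so $|Q|\to1$ in $L^2(\S^2)$ by \eqref{eq:w}. Since $\zeta$ is bounded, $\langle|V|^2\rangle\to1$ and $\langle\zeta\sigma^2\rangle\to0$. Next,
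\[
h^2U=r^2\Big[W(Q)-w(h)-\frac{w'(h)}{2h}\big(|Q|^2-h^2\big)\Big].
\]
Here $w(h)\ge0$ and $r^2w'(h)$ is bounded, so $\langle U\rangle\le o(1)$. Finally,
\[
\Big\langle\frac12|\nabla_\omega Q|^2\Big\rangle\le\frac1{4\pi}\int_{\partial B_{r_k}}e=\frac{\Theta(r_k)+r_k\Theta'(r_k)}{4\pi}\le3+o(1).
\]
Thus $\Psi(+\infty)\le0$.

\emph{Conclusion.} By Proposition~\ref{pr:mono}, $\Psi\equiv0$ and $V=P/\kappa$ maps $\S^2$ into $\Nn$. Write $V=H(n)$ with $n:\S^2\to\S^2$ smooth. The equation $-\Delta_\omega V=6V$ shows that $n$ is a harmonic map and that $3|\nabla n|^2=|\nabla_\omega V|^2=6$. Harmonic maps from $\S^2$ are weakly conformal, so $n$ is a local isometry. Hence $n(\omega)=T\omega$ for some $T\in O(3)$.
\end{proof}

We turn to the topological half of the argument. The next two results do not use the equation.

\begin{lemma}\label{le:omit}
Let $Q$ be of class $C^2$ near $0$, with $Q(0)=0$ and $\nabla Q(0)\ne0$. Suppose that, near $0$, the director has a continuous orientation $n$ outside $Z(Q)$. Then $n$ omits some point of $\S^2$ in a smaller neighbourhood of $0$.
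\end{lemma}

\begin{proof}
Choose a unit vector $v$ with $M=\partial_vQ(0)\ne0$. Replacing $v$ by $-v$ if necessary, we may assume that the two largest eigenvalues of $M$ satisfy $\mu_1>\mu_2$. Let $a$ be a unit eigenvector for $\mu_1$. Let $K$ bound $|\nabla^2Q|$ near $0$, and fix a small $\ell>0$ with $4K\ell<\mu_1-\mu_2$.

Let $|x|\le\ell$. The function
\[
s\mapsto\lambda_1(Q(x+sv))+\frac K2s^2=\max_{|m|=1}\Big(m\cdot Q(x+sv)m+\frac K2s^2\Big)
\]
is a maximum of convex functions on $[0,\ell]$. If $m$ is a unit eigenvector for $\lambda_1(Q(x+sv))$, then $m\cdot\partial_vQ(x+sv)m+Ks$ is a subgradient at $s$.

Assume that $a$ is an eigenvector for $\lambda_1(Q(x))$. Subgradients are monotone, so for $0<s\le\ell$ and every such $m$,
\[
m\cdot\partial_vQ(x+sv)m+Ks\ge a\cdot\partial_vQ(x)a .
\]
It follows that $m\cdot Mm\ge\mu_1-4K\ell>\mu_2$, and hence $m\cdot a\ne0$. An eigenspace of dimension two or more would contain a unit vector orthogonal to $a$. We conclude that
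\begin{equation}\label{eq:segment}
x+sv\notin Z(Q)\quad\text{and}\quad n(x+sv)\cdot a\ne0\qquad\text{for }0<s\le\ell .
\end{equation}

This applies to $x=0$, since $Q(0)=0$. Choose the sign of $a$ so that $n(\ell v)\cdot a>0$. Then choose $\rho\le\ell$ so that $n$ is defined and $n\cdot a>0$ on $B_\rho(\ell v)$. If $n(x)=-a$ for some $x\in B_\rho\setminus Z(Q)$, then \eqref{eq:segment} and continuity give $n(x+\ell v)\cdot a<0$. This is a contradiction.
\end{proof}

\begin{proposition}\label{pr:top}
Let $Q$ be real analytic near a closed ball $D$. Suppose that $\partial D$ misses $Z=Z(Q)$ and has non-zero charge, and that all isotropic points in $D$ are simple. Then:
\begin{enumerate}[(i)]
\item $\sup_D\beta^2(Q)=1$;
\item if the director is orientable in $D\setminus Z$, some component of $Z\cap D$ with non-zero charge contains an isotropic point and an arc issuing from it;
\item $Z\cap D$ contains an arc.
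\end{enumerate}
\end{proposition}

\begin{proof}
(i) Suppose instead that $|J(Q)|\ge\gamma|Q|^3$ in $D$ for some $\gamma>0$. We first show that the zeros of $Q$ form a smooth surface.

Let $Q(x_0)=0$. Every matrix in the range of $\nabla Q(x_0)$ satisfies the same inequality. As $J$ is odd, the unit sphere of this range is disconnected, so the range is a line. Thus $\partial_vQ(x_0)=(v\cdot\nu)M$ for a unit vector $\nu$ and a matrix $M$ with $J(M)\ne0$. Near $x_0$ the set $\{Q:M=0\}$ is a smooth graph over $\nu^\perp$, and it contains all the zeros of $Q$. On a short segment through $x_0$ parallel to $\nu$, and on all nearby parallel segments, $J(Q)$ has opposite signs at the two ends. So $J(Q)$, and with it $Q$, vanishes somewhere on each segment. Near $x_0$, the zero set is therefore the whole graph.

The zero set is thus a compact surface without boundary inside $D$, possibly empty. By the Jordan--Brouwer theorem it has a smooth defining function $\varphi$ on $D$ with $\varphi>0$ on $\partial D$. The field $\widetilde Q=Q/\varphi$ is continuous, and it has no zeros because the zeros of $Q$ are simple. It satisfies $|J(\widetilde Q)|\ge\gamma|\widetilde Q|^3$, so $J(\widetilde Q)$ has constant sign.

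If $J(\widetilde Q)>0$, the director of $\widetilde Q$ is continuous on $D$, and the charge of $\partial D$ is zero. If $J(\widetilde Q)<0$, the eigenvalue $\lambda_3(\widetilde Q)$ is simple and has a continuous unit eigenvector $m$ on $D$. On $\partial D$ the oriented director is orthogonal to $m$, hence homotopic to it, and the charge is again zero. Both cases contradict the hypothesis.

(ii) The compact set $Z\cap D$ is semianalytic, hence triangulable \cite{loj}. It has finitely many components $Z_i$, each of them arcwise connected. Let $n$ orient the director, and let $D_i$ be small disjoint smooth compact neighbourhoods of the $Z_i$. The numbers $d_i=\deg(n,\partial D_i)$ add up to $\deg(n,\partial D)\ne0$. Fix $i$ with $d_i\ne0$.

Suppose that $Z_i$ has no isotropic point. Then $\lambda_3$ is simple on $D_i$, if $D_i$ is small enough. On a double cover $\widetilde D_i$ it has a continuous unit eigenvector $m$. Since $n\perp m$ on the boundary,
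\[
2d_i=\deg(n,\partial\widetilde D_i)=\deg(m,\partial\widetilde D_i)=0,
\]
a contradiction. So $Z_i$ contains an isotropic point. If $Z_i$ were reduced to that point, Lemma~\ref{le:omit} would give $d_i=0$. Hence $Z_i$ contains an arc issuing from it.

(iii) Otherwise $Z\cap D$ is finite. Then $D\setminus Z$ is simply connected and the director is orientable, which contradicts (ii).
\end{proof}

It remains to control solutions far from the core, without using minimality. We first recall the small-energy estimate of \cite{cs,mz}, in a form valid for all critical points.

\begin{lemma}\label{le:small}
There are $\eta,C_0>0$, depending only on $b$, with the following property. If $Q$ solves \eqref{eq:EL} in $B_{2r}(y)$, $|Q|\le1$ and $\Theta(y,r)\le\eta$, then
\[
r^2\sup_{B_{r/4}(y)}e+r\int_{B_{r/4}(y)}|\nabla^2Q|^2\le C_0 .
\]
\end{lemma}

\begin{proof}
On $\Nn$ the Hessian $W''$ is non-negative, and its normal eigenvalues are $2-b$ and $3b$. Near $\Nn$ we therefore have $W''\ge-c\,|W'|$, where $c$ denotes a constant depending on $b$. Away from $\Nn$, $W$ is bounded below by a positive constant. Thus $W''\ge-c(|W'|+W)$ on $\{|Q|\le1\}$, and
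\[
\Delta e=|\nabla^2Q|^2+2\eps^{-2}W''(Q)[\partial_kQ,\partial_kQ]+\eps^{-4}|W'(Q)|^2\ge|\nabla^2Q|^2-c\,e^2 .
\]
The standard argument of \cite{cs} and \cite[Lemma~7]{mz} uses only $-\Delta e\le ce^2$ and \eqref{eq:mono}, and bounds $r^2e$ on $B_{r/2}(y)$. Testing the displayed inequality with a cut-off function then bounds $\nabla^2Q$.
\end{proof}

Since $W'(Q)$ commutes with $Q$, solutions satisfy $\dv(Q\nabla Q-\nabla Q\,Q)=0$. This identity passes to the limits considered below, and for $Q=H(n)$ it is the harmonic map equation for $n$. We also recall that a finite-energy harmonic map $n$ from $\R^2$ or $\S^2$ to $\S^2$ satisfies $\frac12\int|\nabla H(n)|^2=12\pi|\deg n|$; on $\R^2$ this uses the removable singularity theorem of \cite{sacks}. The selection of a good slice in the next proof follows Lin and Wang \cite{lin,lw}.

\begin{lemma}\label{le:cone}
Let $Q_j$ solve \eqref{eq:EL} in $B_{R_j}$ with $\eps=\eps_j\to0$, $R_j\to\infty$ and $|Q_j|\le1$. Suppose that there is $\theta\in(0,12\pi]$ such that $\Theta_j(0,r)\to\theta$ for every $r>0$. Then $\theta=12\pi$. Moreover, a subsequence converges locally uniformly in $\R^3\setminus\{0\}$ to $H(n(x/|x|))$, where $n:\S^2\to\S^2$ has degree $\pm1$.
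\end{lemma}

\begin{proof}
We pass to subsequences without comment. By \eqref{eq:mono}, the functions $F_j=|\partial_rQ_j|^2+\eps_j^{-2}W(Q_j)$ tend to zero in $L^1_{\rm loc}(\R^3\setminus\{0\})$, and
\[
f_j(r)=\int_{\partial B_r}F_j+r\,\partial_r\Theta_j(0,r)
\]
tends to zero in $L^1(\frac12,3)$. The weak $L^1$ bound for the maximal function gives radii $r_j\in[1,2]$ with
\begin{equation}\label{eq:max}
\sup_{0<\rho<1/2}\ \frac1\rho\int_{r_j-\rho}^{r_j+\rho}f_j\,dr\to0 .
\end{equation}
In particular $f_j(r_j)\to0$. On $S_j=\partial B_{r_j}$, formula \eqref{eq:mono} and the first identity in \eqref{eq:stress} give
\begin{equation}\label{eq:balance}
\int_{S_j}e_j\to\theta,\qquad \int_{S_j}e_j\,\frac x{|x|}=\int_{S_j}\partial_rQ_j:\nabla Q_j\to0 .
\end{equation}

\emph{Step 1: there is $\rho>0$ such that $\max_{y\in S_j}\Theta_j(y,\rho)\le\eta$ along a subsequence.} If not, there are $\rho_j\to0$ and $y_j\in S_j$ with
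\[
\Theta_j(y_j,\rho_j)=\max_{y\in S_j}\Theta_j(y,\rho_j)=\eta .
\]
Rotate the coordinates so that $y_j$ lies on the $x_3$-axis, and put $u_j(x)=Q_j(y_j+\rho_jx)$. These maps solve \eqref{eq:EL} with parameter $\eps_j/\rho_j$. Their energies are locally bounded by \eqref{eq:mono}, so their energy densities converge to a measure $\mu$ with $\mu(\overline B_1)\ge\eta$. By \eqref{eq:max}, both $|\partial_3u_j|^2$ and the potential term tend to zero in $L^1_{\rm loc}$. Then \eqref{eq:stress} gives $\partial_3\mu=0$.

Lemma~\ref{le:small} applies with radius one at every point of the rescaled sphere. So in the slab $\{|x_3|<1/4\}$, the maps $u_j$ converge locally uniformly and in $W^{1,2}_{\rm loc}$ to a Lipschitz map $u(x_1,x_2)$. Hence $\mu=\frac12|\nabla u|^2dx$ in the slab, and therefore everywhere. In particular $u$ is not constant.

If $\eps_j/\rho_j\to\infty$, then $u$ is a bounded harmonic function on $\R^2$, which is impossible. So we may assume that $\eps_j/\rho_j$ is bounded. Then $W(u)=0$, and $u$ is a harmonic map into $\Nn$. The rescaled spheres converge to the plane $\{x_3=0\}$, so lower semicontinuity gives
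\[
\frac12\int_{\{x_1^2+x_2^2<R^2\}}|\nabla u|^2\le\liminf_{j\to\infty}\int_{S_j\cap B_{2R\rho_j}(y_j)}e_j\le\theta\qquad\text{for every }R .
\]
Thus $u$ has finite energy, and this energy is at least $12\pi\ge\theta$. Asymptotically, all the energy on $S_j$ is then concentrated at $y_j$. This contradicts the second limit in \eqref{eq:balance}.

\emph{Step 2: convergence.} Now let $\mu$ be the limit of $e_j\,dx$ in $\R^3\setminus\{0\}$. The second identity in \eqref{eq:stress} gives $\dv(x\mu)=\mu$, so $\mu$ is homogeneous of degree $-2$. By Step 1 and Lemma~\ref{le:small}, $\mu$ has bounded density in a spherical shell. Hence $\mu\le c|x|^{-2}dx$, and Lemma~\ref{le:small} applies near every $x\ne0$.

It follows that $Q_j$ converges locally uniformly and in $W^{1,2}_{\rm loc}(\R^3\setminus\{0\})$ to a harmonic map of the form $H(n(x/|x|))$. Its energy in $B_2\setminus B_1$ is $12\pi|\deg n|$. This energy also equals $\lim\,(2\Theta_j(0,2)-\Theta_j(0,1))=\theta$. Hence $|\deg n|=1$ and $\theta=12\pi$.
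\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:1}]
By \eqref{eq:growth} and \eqref{eq:mono}, $\Theta(0,r)$ increases to some $\theta\in(0,12\pi]$. Lemma~\ref{le:cone} applies to $Q(R_j\,\cdot)$ for every sequence $R_j\to\infty$. Hence
\begin{equation}\label{eq:density}
\lim_{r\to\infty}\Theta(0,r)=12\pi,
\end{equation}
$\dist(Q,\Nn)\to0$ at infinity, $Z$ is compact, and large spheres have charge one.

The three cases are mutually exclusive, since in case (H) the set $Z$ is a point. Suppose that (H) fails. By Proposition~\ref{pr:rigid}, all isotropic points are simple. Proposition~\ref{pr:top}, applied in a large ball, gives $\sup\beta^2(Q)=1$. It also gives (S) if the director is orientable.

Otherwise the director is reversed along some loop $\Gamma$, and so $\Gamma$ is non-zero in $H_1(\R^3\setminus Z;\mathbb Z_2)$. By Alexander duality, the polyhedron $Z$ contains a mod~$2$ cycle that has odd linking number with $\Gamma$. This cycle is a sum of simple closed curves, and one of them has odd linking number with $\Gamma$. This is (R).
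\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:2}]
(i) The energy densities of $Q_j$ converge in $L^1$ to $\frac12|\nabla Q^0|^2$. By Lemma~\ref{le:small}, $Q_j\to Q^0$ uniformly on compact subsets of $D\setminus\{x_*\}$. So $\partial D$ has charge one for large $j$, and we can choose $y_j\in Z(Q_j)\cap D$. The cone $\{\lambda_1=\lambda_2\}$ is at a positive distance from $\Nn$, so $y_j\to x_*$. From \eqref{eq:bcl} and \eqref{eq:mono},
\begin{equation}\label{eq:upper}
\limsup_{j\to\infty}\Theta_j(y_j,r_j)\le12\pi\qquad\text{whenever }r_j\to0 .
\end{equation}
By elliptic estimates, a subsequence of $Q_j(y_j+\eps_j\,\cdot)$ converges in every $C^k_{\rm loc}$ to an entire solution $Q_\infty$. By \eqref{eq:upper}, it satisfies \eqref{eq:growth}. Since $W(Q_\infty(0))>0$, that bound prevents $Q_\infty$ from being constant. So $Q_\infty$ is a core.

If \eqref{eq:neck} fails, then along a subsequence there are $z_j\in D$ such that $\dist(Q_j(z_j),\Nn)$ stays away from zero and $\rho_j=|z_j-y_j|$ satisfies $\rho_j/\eps_j\to\infty$. Necessarily $\rho_j\to0$. By \eqref{eq:mono}, \eqref{eq:upper} and \eqref{eq:density} for $Q_\infty$, we have $\Theta_j(y_j,r\rho_j)\to12\pi$ for every $r>0$. Lemma~\ref{le:cone}, applied to $Q_j(y_j+\rho_j\,\cdot)$, contradicts the choice of $z_j$.

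By \eqref{eq:neck}, all points of $Z(Q_j)\cap D$ lie within $O(\eps_j)$ of $y_j$. If infinitely many $Q_j$ have a degenerate isotropic point in $D$, then $Q_\infty$ has one too, and it is an RH solution by Proposition~\ref{pr:rigid}. We use this observation in both (ii) and (iii).

(ii) For large $j$, all isotropic points of $Q_j$ in $D$ are simple, and Proposition~\ref{pr:top} gives the first two assertions. By Theorem~\ref{th:1}, there is a closed ball on which $Q_\infty\ne0$ and $\beta^2(Q_\infty)>\delta$. So $\{x\in D:\beta^2(Q_j)>\delta\}$ contains a ball of radius $c\,\eps_j$. By \eqref{eq:neck}, it is contained in a ball of radius $R\eps_j$. Here $c,R>0$ do not depend on $j$.

(iii) By Proposition~\ref{pr:top}, $Q_j$ has a degenerate isotropic point $z_j\in D$ for large $j$. Hence $Q_\infty$ is an RH solution, and $(z_j-y_j)/\eps_j$ converges to its only zero. The maps $u_j=Q_j(z_j+\eps_j\,\cdot)$ then converge in $C^2_{\rm loc}$ to $u=h(|x|)H(Tx/|x|)$. Both $u_j$ and $u$ vanish at the origin together with their gradients. On each ball $B_R$, Taylor's formula gives
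\[
|u_j(x)-u(x)|\le o(1)\,|x|^2\le o(1)\,|u(x)| .
\]
Together with \eqref{eq:neck}, this shows that $Q_j\ne0$ in $D\setminus\{z_j\}$ for large $j$, and that $\dist(Q_j/|Q_j|,\Nn)\to0$ uniformly there. The remaining assertions follow.

(iv) For $\phi\in C^\infty_c(\R^3;S_0)$, compare $Q_j$ with $Q_j+\phi((\cdot-y_j)/\eps_j)$, rescale, and pass to the limit using (i).
\end{proof}

\section{Conclusions}\label{sec:4}

At every temperature at or below supercooling, the core of a nematic point defect is either the radial hedgehog or a strongly biaxial object that contains a line of defects. Strong biaxiality is thus not a feature of the low-temperature limit alone. For minimizers it appears whenever one explicit solution, given by an ordinary differential equation, fails to minimize the energy in $\R^3$.

Proposition~\ref{pr:rigid} also excludes new cores with high symmetry. The rotation groups of the cube and of the icosahedron fix no non-zero element of $S_0$ or of $\R^3\otimes S_0$. A core that is equivariant under either group therefore has a degenerate isotropic point at the origin, and is an RH solution.

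Our description of cases (R) and (S) is topological. We do not prove that minimizing cores are axially symmetric or that they contain only one ring. Nor do we decide which of the three types has least energy at a given temperature. The proof of Proposition~\ref{pr:mono} uses $b\le1$, so it does not cover the interval $1<b<3/2$ between the supercooling temperature and the nematic--isotropic transition. It also relies on the one-constant form of the elastic energy. Lemma~\ref{le:omit} and Proposition~\ref{pr:top} are free of both restrictions.

\end{document}
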